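\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\conv}{\operatorname{conv}}

\title{On the Longest Cycles in Convex Polytopes \\ and Triangulated Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the graph formed by the $n$ vertices and the edges of a convex polytope of dimension $d\geq 3$.
It has been known since the 1960s that all of its paths may be shorter than a fractional power of $n$.
We show that such a graph always has a cycle of length at least $n^{c_d}$, where $c_d>0$ depends only on $d$.
This extends a theorem of Jackson and Wormald from $d=3$ to every dimension.
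We also show that any $k$ prescribed vertices include $k^{c_d}$ that lie on a common cycle.
Finally, we prove the same bounds for triangulations of closed manifolds, with an exponent that does not depend on the topology, and for connected locally Hamiltonian graphs.
\end{abstract}

\section{Introduction}

The graph of a convex polytope need not be Hamiltonian, and it can be very far from being so.
Start with a simplicial polytope and glue a shallow pyramid onto each facet.
The new vertices are pairwise nonadjacent, so a path has to use an old vertex between any two of them, and repeating the operation makes all paths short.
In this paper we study how short they can become.
Let $p(n,d)$ be the largest integer such that the graph of every $d$-dimensional polytope with $n$ vertices has a path with that many vertices.

The study of $p(n,d)$ goes back to Gr\"unbaum and Motzkin~\cite{GM}, who proved that $p(n,d)=O(n^{\alpha})$ for some $\alpha<1$ whenever $d\geq 3$.
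Moon and Moser~\cite{MM} improved this to $O(n^{\log 2/\log d})$.
For $d=3$, where the graphs in question are the 3-connected planar graphs, a polynomial lower bound was first obtained by Jackson and Wormald~\cite{JW1}.
The exponent was raised by Gao and Yu~\cite{GY}, and Chen and Yu~\cite{CY} reached the optimal value $\log 2/\log 3$.
Polynomial bounds are also known for 3-connected graphs of bounded degree~\cite{JW2}, of bounded genus~\cite{BMT}, or with no $K_{3,t}$ minor for a fixed $t$~\cite{CYZ}.
None of these covers dimension $d\geq4$, where the degrees are unbounded and every complete graph occurs.
Combining the bounded degree theorem with induction on the dimension gives $p(n,d)\geq\exp\big(\Omega((\log n)^{1/(d-2)})\big)$.
We know of no better bound for $d\geq 4$, and in particular of none that is a power of $n$.

We fix some terminology before giving the results.
Graphs are finite and simple, and we often identify a path with its vertex set.
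A nonempty vertex set $A$ is \emph{connected} if the induced subgraph $G[A]$ is, and $N(A)$ denotes the set of vertices outside $A$ that have a neighbour in $A$.
For $0<a\leq1$, a graph is \emph{$a$-traceable} if for every set $X$ of its vertices, some path contains at least $|X|^a$ vertices of $X$.

Our main result is that the lower bound is polynomial in every dimension.

\begin{theorem}
\label{thm:polytope}
For every $d\geq3$ there is $c_d>0$ with the following property.
If $X$ is any set of vertices of a $d$-dimensional polytope, then the graph of the polytope has a cycle containing at least $|X|^{c_d}$ vertices of $X$.
In particular, $p(n,d)\geq n^{c_d}$.
\end{theorem}

Together with the upper bounds above, this shows that $\log p(n,d)=\Theta(\log n)$ for each fixed $d\geq 3$.
We do not determine the best exponent, and the one given by our proof is very small.

The same question can be asked for other cell complexes.
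The bound in~\cite{BMT} for graphs on a surface deteriorates as the genus grows.
A graph is \emph{locally Hamiltonian} if the neighbourhood of each vertex induces a Hamiltonian graph, as happens in every triangulation of a closed surface.
Longest paths in such graphs were studied by Entringer and MacKendrick~\cite{EM}, and they can have length $O(\sqrt n)$.
We obtain lower bounds that are independent of the topology.

\begin{theorem}
\label{thm:manifold}
There are positive constants $c'_2,c'_3,\dots$ such that the following statements hold for every set $X$ of vertices of a graph $G$.
\begin{itemize}
\item[(a)] If $G$ is connected and locally Hamiltonian, or is the graph of a polyhedral map on a closed surface, then some cycle contains at least $|X|^{c'_2}$ vertices of $X$.
\item[(b)] If $G$ is the graph of a triangulation of a closed connected manifold of dimension $k\geq2$, then some cycle contains at least $|X|^{c'_k}$ vertices of $X$.
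\end{itemize}
\end{theorem}

Both theorems come from a statement that passes from links to the whole graph.
A \emph{link system} on $G$ assigns to each vertex $v$ a set $L(v)\subseteq V(G)\setminus\{v\}$, its \emph{link}, in such a way that
\begin{enumerate}
\item[(L1)] $N(v)\subseteq L(v)$, and $u\in L(v)$ if and only if $v\in L(u)$;
\item[(L2)] $G[L(v)]$ is 2-connected; and
\item[(L3)] $L(u)\cap L(v)\neq\emptyset$ for every edge $uv$.
\end{enumerate}

\begin{theorem}
\label{thm:local}
For every $a\in(0,1]$ there is $c>0$ with the following property.
Let $G$ be a connected graph with a link system in which every $G[L(v)]$ is $a$-traceable.
Then for every $X\subseteq V(G)$, some cycle contains at least $|X|^c$ vertices of $X$.
\end{theorem}

Traceability of the links cannot be omitted.
A complete binary tree together with three universal vertices is 4-connected, and its neighbourhoods form a link system, but its paths have length $O(\log n)$.

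The proof of Theorem~\ref{thm:local} builds on two observations that Ebrahimzadeh, Farczadi, Gao, Mehrabian, Sato, Wormald and Zung~\cite{RAN} used for random Apollonian networks.
The first, in the proof of their Theorem~1.2(a), is that one can join paths found recursively in the heaviest pieces of a subdivision, and that the concavity of a small power pays for the pieces left out.
This gives our induction its shape.
The second, their Lemma~3.1, is that a path uses up a vertex of a separator whenever it moves from one piece to another.
They apply it to show that paths are short.
We apply it in the opposite direction: since the links do have long paths, a small separator cannot leave many dangling pieces.
In an Apollonian network the pieces are given in advance and are cut off by triangles.
Most of our work consists of finding suitable pieces in a graph with no such structure.

Section~\ref{sec:prelim} collects basic tools, and Section~\ref{sec:combs} shows how to route a path through many specified vertices.
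Theorem~\ref{thm:local} is proved in Section~\ref{sec:lower}, and Theorems~\ref{thm:polytope} and~\ref{thm:manifold} in Section~\ref{sec:polytopes}.

\section{Preliminaries}
\label{sec:prelim}

For a vertex set $A$, an \emph{$A$-path} is a path with at least one edge whose ends are in $A$ and whose other vertices are not.
We need the following special case of a theorem of Chudnovsky, Geelen, Gerards, Goddyn, Lohman and Seymour~\cite{CGGGLS}.

\begin{theorem}
\label{thm:nonzero}
Let the edges of a graph $H$ be labelled by vectors over the field with two elements, and call a path \emph{nonzero} if its labels have nonzero sum.
For every $A\subseteq V(H)$ and every integer $r\geq1$, either $H$ has $r$ vertex-disjoint nonzero $A$-paths, or some set of at most $2r-2$ vertices meets all nonzero $A$-paths.
\end{theorem}

An \emph{ear} of a path $Q$ is a $V(Q)$-path.
The next statement also appears in Kakimura, Kawarabayashi and Marx~\cite{KKM}.

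\begin{corollary}
\label{cor:ears}
Let $Q$ be a path in $H$ and let $U\subseteq V(H)\setminus Q$.
Either $Q$ has $r$ vertex-disjoint ears that each meet $U$, or some set of at most $2r-2$ vertices meets every ear that meets $U$.
\end{corollary}

\begin{proof}
Give the edges incident with $U$ linearly independent labels, give the other edges the label $0$, and apply Theorem~\ref{thm:nonzero}.
\end{proof}

\begin{lemma}
\label{lem:zigzag}
If a path $Q$ has $k$ vertex-disjoint ears, then the union of $Q$ and these ears contains a path that includes at least $k^{1/3}$ of the ears.
\end{lemma}

\begin{proof}
Each ear spans an interval of $Q$.
Among $k$ intervals, either at least $k^{1/3}$ are pairwise disjoint, or at least $k^{2/3}$ have a common point.
In the first case, replace the disjoint intervals by their ears.
In the second case, the Erd\H{o}s--Szekeres theorem~\cite{ES} gives $\ell\geq k^{1/3}$ ears with ends $x_i,y_i$ such that $x_1<\dots<x_\ell$ along $Q$, and the $y_i$ come after $x_\ell$ in increasing or decreasing order.
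Take the first ear from $x_1$ to $y_1$, follow $Q$ to $y_2$, take the second ear to $x_2$, follow $Q$ to $x_3$, and so on.
\end{proof}

From now until the end of Section~\ref{sec:lower}, $G$ satisfies the hypotheses of Theorem~\ref{thm:local} and $X$ is fixed.
The vertices of $X$ are called \emph{marks}, and the \emph{weight} $w(A)$ of a set or subgraph $A$ is the number of marks in it.
We write
$$A^*=A\cup\bigcup_{v\in A}L(v),\qquad A^{**}=(A^*)^*\:.$$
If $A$ is connected, then so is $A^*$.
By (L1), $A^*$ meets a set $Z$ if and only if $A$ meets $Z^*$, and the same holds with two stars.

\begin{lemma}
\label{lem:detour}
Let $A$ be a connected set.
\begin{itemize}
\item[(a)] If $|Y|\leq2$, then any two vertices of $A\setminus Y$ are joined by a path in $G[A^*]-Y$. In particular, $G$ is 3-connected.
\item[(b)] Let $Q$ be a path with at least two vertices that meets $A$, let $x\in A$, and let $v\neq x$. Then $G[A^*]-v$ contains a path from $x$ to $Q$.
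\end{itemize}
\end{lemma}

\begin{proof}
For (a), start with a path in $G[A]$ joining the two vertices.
If it contains $y\in Y$ and neither neighbour of $y$ on the path is in $Y$, then we can bypass $y$ inside $G[L(v)]-Y$ with $v=y$, since this graph is connected by (L2).
If it contains two consecutive vertices $y,y'\in Y$, then we can bypass both inside $G[L(y)]-y'$ and $G[L(y')]-y$.
These two graphs are connected, and they have a common vertex by (L3).

For (b), take a path in $G[A]$ from $x$ to some $q\in Q$.
If $q\neq v$, apply (a).
Otherwise, stop the path just before $q$, and continue inside $G[L(q)]$ to a neighbour of $q$ on $Q$.
\end{proof}

The last lemma of this section is a weighted and localized form of a theorem of Bondy and Locke~\cite{BL}, with a weaker constant.

\begin{lemma}
\label{lem:close}
For every path $Q$, the graph $G[Q^*]$ has a cycle of weight at least $w(Q)/8$.
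\end{lemma}

\begin{proof}
Every vertex $v$ lies on a cycle in $G[\{v\}^*]$, which settles the case $|Q|\leq2$.
If $|Q|\geq3$ and the ends of $Q$ are adjacent, there is nothing to prove.
Otherwise, Lemma~\ref{lem:detour}(a) and Menger's theorem give three internally disjoint paths $P_1,P_2,P_3$ in $G[Q^*]$ between the ends of $Q$.
Choose them with as few edges outside $Q$ as possible.
A \emph{rung} is a subpath of $Q$, with at least one edge, that has its ends but no other vertex and no edge in $P_1\cup P_2\cup P_3$.

No rung has both ends on one $P_i$.
Otherwise we could substitute it for a segment of $P_i$, and that segment has an edge outside $Q$ because $Q$ contains no cycle.
Similarly, two rungs between $P_i$ and $P_j$ cannot have their ends in strictly opposite orders on these paths.
Otherwise we could exchange the tails of $P_i$ and $P_j$ along the rungs, and discard two segments that form a cycle together with the rungs.

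So the rungs between $P_i$ and $P_j$ can be listed with their ends in nondecreasing order on both paths.
Each vertex is an end of at most two rungs.
Hence the rungs in odd positions are disjoint, and so are those in even positions.
Each of these two families lies on a path that alternates between $P_i$ and $P_j$, and the third path closes it into a cycle.
These six cycles, together with $P_1\cup P_2$ and $P_1\cup P_3$, cover $Q$.
\end{proof}

\section{Paths through the tips of a comb}
\label{sec:combs}

In this section we show that, given many vertices attached to a path or lying near it, there is another path through polynomially many of them.
A \emph{comb} consists of a path $Q$, its \emph{spine}, and pairwise disjoint paths called \emph{teeth}.
Each tooth meets $Q$ in exactly one vertex, which is one of its ends, and the other end is its \emph{tip}.
A tooth may be a single vertex of $Q$.

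\begin{lemma}
\label{lem:comb}
There is $b_1=b_1(a)>0$ with the following property.
Let $H$ be an induced subgraph of $G$ that contains a comb with $k$ teeth, and suppose that $P^{**}\subseteq V(H)$ for every tooth $P$.
Then some path in $H$ contains at least $k^{b_1}$ tips.
\end{lemma}

\begin{proof}
Any two tips lie on a path in the comb.
So, by decreasing $b_1$, it is enough to consider large $k$.
We may also assume that the set $U$ of tips outside the spine $Q$ has size at least $k/2$.
Let $r=\lceil k^{a/3}\rceil$.
If $Q$ has $r$ disjoint ears in $H$ that meet $U$, then Lemma~\ref{lem:zigzag} gives a path through at least $k^{a/9}$ tips.
Suppose it does not.
By Corollary~\ref{cor:ears}, some set $Y$ with $|Y|<2r$ meets all ears in $H$ that meet $U$.

At least $k/4$ teeth $P_i$ avoid $Y$ and have their tip $x_i$ in $U$.
For each of them, Menger's theorem gives a vertex $v_i\neq x_i$ such that $Y\cup\{v_i\}$ separates $x_i$ from $Q$ in $H$.
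Necessarily $v_i\in P_i$.
Let $R_i$ be the component of $H-Y-v_i$ that contains $x_i$.
For $j\neq i$, the tooth $P_j$ reaches $Q$ and avoids $Y\cup\{v_i\}$, so it is disjoint from $R_i$.
Thus $R_i$ contains neither $v_j$ nor $x_j$.
If $R_i$ met $R_j$, we would therefore have $R_i\subseteq R_j$, whereas $x_i\notin R_j$ by symmetry.
So the $R_i$ are pairwise disjoint.

Let us count how many of them a path in $H$ can meet.
If the path meets $R_i$ and has no end there, then the vertices just before its first visit and just after its last visit are distinct members of $Y\cup\{v_i\}$.
So the path has an edge between $R_i$ and $Y$.
It has at most $2|Y|$ edges incident with $Y$, and hence it meets at most $4r+2$ of the $R_i$.

On the other hand, by Lemma~\ref{lem:detour}(b) there is a path from $x_i$ to $Q$ in $G[P_i^*]-v_i$.
It must leave $R_i$ through a vertex $y_i\in Y\cap P_i^*$.
Some vertex $y$ equals $y_i$ for at least $k/(8r)$ indices $i$.
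The link $L(y)$ meets each of the corresponding sets $R_i$, and it is contained in $V(H)$.
Since $G[L(y)]$ is $a$-traceable, some path in $H$ meets at least $(k/(8r))^a$ of the $R_i$.
For large $k$ this exceeds $4r+2$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:near}
There is $b_2=b_2(a)>0$ such that, for every path $Q$ and every $U\subseteq Q^{**}$, some path in $G$ contains at least $|U|^{b_2}$ vertices of $U$.
\end{lemma}

\begin{proof}
As before, we may assume that $k=|U|$ is large.
Suppose first that $U\subseteq Q^*$.
If there are at least $\sqrt k$ disjoint paths from $U$ to $Q$, apply Lemma~\ref{lem:comb} with $H=G$.
Otherwise some set $Y$ of fewer than $\sqrt k$ vertices meets all such paths.
For $u\in U$, the connected set $\{u\}^*$ meets $Q$, so it meets $Y$.
Hence $U\subseteq Y^*$, and some link contains at least $\sqrt k-1$ vertices of $U$.
This link is $a$-traceable, which proves the lemma in this case.

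In general, choose for each $u\in U$ a vertex $f(u)\in Q^*$ with $u\in\{f(u)\}^*$.
If $f$ takes some value at least $\sqrt k$ times, apply the first case to that one-vertex path.
Otherwise $f$ takes at least $\sqrt k$ values, and the first case gives a path $Q_1$ through polynomially many of them.
Then $Q_1^*$ contains at least as many vertices of $U$, and we apply the first case to $Q_1$.
\end{proof}

A \emph{balanced separator} of a connected set $A$ is a set $S\subseteq A$ such that every component of $G[A\setminus S]$ has weight at most $w(A)/2$.
When there is no small one, we can find a comb with its tips far apart, in the following sense.

\begin{lemma}
\label{lem:linked}
Let $A$ be a connected set with no balanced separator of fewer than $k$ vertices.
Let $\mathcal P$ be a family of disjoint subsets of $A$, each of weight at most $w(A)/(4k)$, that covers all but at most $w(A)/4$ marks of $A$.
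Then $G[A]$ contains a comb with $k$ teeth whose tips are marks in distinct members of $\mathcal P$.
\end{lemma}

\begin{proof}
Take a depth-first search tree of $G[A]$.
Starting at the root, move to a child whose subtree has more than half of the weight, for as long as there is one.
The resulting path $Q$ is a balanced separator.

For each member of $\mathcal P$, add a new vertex adjacent to its marks.
If there are $k$ disjoint paths from the new vertices to $Q$, we obtain the comb.
Otherwise there is a cut with fewer than $k$ vertices.
Let $Y$ be its intersection with $A$.
Some component of $G[A\setminus Y]$ has weight greater than $w(A)/2$, and this component must meet $Q$.
At most $w(A)/4$ of its marks are not covered by $\mathcal P$, and at most $w(A)/4$ lie in members whose new vertex is in the cut.
Any remaining mark gives a path that avoids the cut, a contradiction.
\end{proof}

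\section{Lower bound for a longest cycle}
\label{sec:lower}

In this section we prove Theorem~\ref{thm:local}.
The induction runs over connected sets, with a penalty for having many neighbours.

\begin{lemma}
\label{lem:main}
There are $\beta,\gamma>0$, depending only on $a$, such that the following holds.
If $R$ is connected, $s\geq2$ and $|N(R)|\leq s$, then $G[R]$ has a path of weight at least $\big(w(R)/s^{\beta}\big)^{\gamma}$.
\end{lemma}

The theorem follows quickly from this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Apply Lemma~\ref{lem:main} with $R=V(G)$ and $s=2$, and then Lemma~\ref{lem:close}.
This gives a cycle of weight at least $(|X|/2^\beta)^\gamma/8$, which is at least $|X|^{\gamma/2}$ when $|X|$ is large.
Any two vertices of $G$ lie on a cycle, so the bounded values of $|X|$ are covered by decreasing the exponent.
\end{proof}

It remains to prove Lemma~\ref{lem:main}, and we begin with an outline.
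Among paths that meet many disjoint heavy subsets of $R$, we choose one that is best for a score which strongly rewards the number of subsets.
Maximality implies that little weight lies in light sets near any one path.
It follows that $R$ has small separators, and that most of its weight lies in pieces that stay away from any given path and from any given small set.
We route a path through many such pieces, apply the induction hypothesis to a smaller piece inside each of them, and attach the results as ears.
If no suitable path can be kept inside $R$, we find instead a heavy subset of $R$ with far fewer neighbours.

Let $b=\min\{b_1,b_2,1\}$ and $B=4/b$.
A \emph{threading} of $R$ of \emph{size} $m\geq1$ consists of a path in $G$ and disjoint connected sets $O_1,\dots,O_m\subseteq R$, each of which meets the path and has positive weight.
Its \emph{score} is $m^B\min_i w(O_i)$.

\begin{lemma}
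\label{lem:start}
For every $r\geq1$ there is $K=K(r,a)\geq2$ such that every connected set $R$ with $w(R)\geq K$ has a threading of size at least $r$ and score at least $w(R)/K$.
\end{lemma}

\begin{proof}
Let $p=\lceil r^{1/b}\rceil$ and $K=p2^{p+2}$.
In a rooted spanning tree of $G[R]$, let $Q$ be a path from the root to a leaf that always enters a heaviest subtree.
The single vertices of $Q$ and the subtrees hanging from $Q$ partition $R$ into connected sets, all of which meet $Q^*$.
Let their weights be $w_1\geq w_2\geq\cdots$.

Add up these weights from the bottom of $Q$ to the top.
By the choice of $Q$, each hanging subtree at most doubles the running total.
So deleting $p$ hanging subtrees leaves weight at least $w(R)/2^p$, and therefore
$$\sum_{i>p}w_i\geq \frac{w(R)}{2^p}-p\geq\frac{w(R)}{2^{p+1}}\:.$$
Since $\sum i^{-2}<2$, some $i>p$ has $w_i\geq w(R)/(2^{p+2}i^2)$.
By Lemma~\ref{lem:near}, some path meets at least $i^b\geq r$ of the first $i$ sets.
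This threading has score at least $w_ii^4\geq w(R)/K$.
\end{proof}

We now fix the constants.
Choose $s_1\geq2^{20}$ such that all $s\geq s_1$ satisfy
\begin{equation}
\label{eq:s1}
\lfloor s^{1/3}\rfloor^b\geq s^{b/4}\geq2^{24},\qquad s^{1/3}\left(1+41B^2\log_2s\right)\leq\sqrt s\:.
\end{equation}
Let $K=K(s_1^B,a)$, and put
$$\beta=10^5B^2,\qquad C=\max\{B^3,\log_2K\},\qquad\gamma=\frac1{6\cdot10^5\,\beta C}\:.$$

We argue by induction on $W=w(R)$, for all $s$ simultaneously.
If $W<K$, then a path through $\min\{W,2\}$ marks suffices, because $K^\gamma\leq2$.
So assume that $W\geq K$ and that Lemma~\ref{lem:main} holds for all smaller weights.

If $s\leq s_1$, choose a threading with the largest score among those of size at least $s_1^B$.
If $s>s_1$, choose one with the largest score among all threadings.
Denote its sets by $O_1,\dots,O_m$ and its score by $\Sigma$.
Let $\rho=\max\{m^B,K\}$ when $s\leq s_1$, and $\rho=\max\{m^B,s\}$ when $s>s_1$.
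By Lemma~\ref{lem:start} in the first situation, and by comparison with the threading $O_1=R$ in the second, we have
\begin{equation}
\label{eq:rho}
\rho\geq\max\{s,m^B,2^{20}\},\qquad W\leq\rho\Sigma\:.
\end{equation}
In both situations,
\begin{equation}
\label{eq:max}
\text{no threading of $R$ of size at least $m$ has score greater than $\Sigma$.}
\end{equation}
Say that a number $k$ is \emph{ample} if $2^{24}\leq k\leq\rho\leq k^C$.
We distinguish two cases.

\emph{Case I: $m\geq s^B$.}
This includes every $s\leq s_1$, and here always $m\geq s_1^B$.
Choose any vertices $x_i\in O_i$, and join each $x_i$ to the path of the threading inside $O_i$.
This gives a comb, so by Lemma~\ref{lem:comb} some path in $G$ contains at least $m^b$ of the $x_i$.
Deleting $N(R)$ cuts it into at most $s+1\leq m^{b/2}$ subpaths, each contained in $R$ or disjoint from $R$.
Every $k$ between $m^{b/2}$ and $m$ is ample, so
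\begin{equation}
\label{eq:caseI}
\text{for any $x_i\in O_i$, some path in $G[R]$ contains an ample number of the $x_i$.}
\end{equation}

\emph{Case II: $m<s^B$.}
Here $s>s_1$ and $\rho\leq s^{B^2}$.

Suppose that $W<\rho^{10^5}$.
In Case I, taking the $x_i$ to be marks gives a path of weight at least $\rho^{1/C}\geq W^\gamma$.
In Case II we have $W<s^\beta$, and a single mark suffices.
So we may assume that $W\geq\rho^{10^5}$.
For positive integers $j$, define
$$u_j=\Sigma\rho^{-j}\:.$$
Note that $u_j\geq W\rho^{-j-1}$, that $u_j\geq1$ for $j<10^5$, and that $w(O_i)\geq u_1$ for all $i$.
The next four lemmas refer to this setting and apply in both cases.

\begin{lemma}
\label{lem:sparse}
Let $Z$ be a union of at most $z$ paths, some of which may be single vertices.
Consider disjoint connected subsets of $R$, each of which meets $Z^{**}$ and has weight at most $u_j$.
Their total weight is at most $3z\Sigma\rho^{-3j/4}$.
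\end{lemma}

\begin{proof}
It is enough to treat $z=1$.
Let the positive weights be $w_1\geq w_2\geq\cdots$, and let $i_0=\rho^{j/4}$.
For $i\geq i_0$, Lemma~\ref{lem:near} gives a path meeting at least $i^b\geq\rho^{1/B}\geq m$ of the first $i$ sets.
So $w_ii^4\leq\Sigma$ by (\ref{eq:max}).
The total weight is thus at most
$$(i_0+1)u_j+\Sigma\int_{i_0}^\infty x^{-4}\,\mathrm dx\leq3\Sigma\rho^{-3j/4}\:.\qedhere$$
\end{proof}

\begin{lemma}
\label{lem:separator}
If $j\leq10^4$, then every connected set $A\subseteq R$ with $w(A)\geq u_j$ has a balanced separator with at most $\rho^j$ vertices.
\end{lemma}

\begin{proof}
In a rooted spanning tree of $G[A]$, repeatedly find a lowest vertex whose subtree has weight at least $u_{3j}$, and cut off that subtree.
The parts obtained are disjoint and connected, and they cover all but fewer than $u_{3j}\leq w(A)/4$ marks of $A$.
Each part consists of one vertex and some adjacent subtrees of weight less than $u_{3j}$.
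By Lemma~\ref{lem:sparse}, its weight is at most $4\Sigma\rho^{-9j/4}$.
For $k=\lceil\rho^j\rceil$ this is at most $w(A)/(4k)$, since $\rho\geq2^{20}$.

Suppose that $A$ has no balanced separator of fewer than $k$ vertices.
Then Lemmas~\ref{lem:linked} and~\ref{lem:comb} give a path in $G$ that meets at least $k^b\geq m$ parts.
This is a threading with score at least $k^4u_{3j}>\Sigma$, contrary to (\ref{eq:max}).
\end{proof}

To \emph{split} a connected subset of $R$ \emph{down to $u_j$} means to remove a balanced separator from it, then from each remaining component, and so on, treating only sets of weight greater than $u_j$.
The treated sets with weight in $(2^iu_j,2^{i+1}u_j]$ are disjoint.
So at most $2W/u_j\leq2\rho^{j+1}$ sets are treated in all.
Each final component lies in at most $1+(j+1)\log_2\rho$ of them.

For $2\leq j\leq10^4$, split $R$ down to $u_j$ using Lemma~\ref{lem:separator}, and let $S_j$ consist of $N(R)$ and all removed vertices.
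Then
\begin{equation}
\label{eq:Sj}
|S_j|\leq s+2\rho^{2j+1}\leq\rho^{2j+2}\:.
\end{equation}
The components of $G[R\setminus S_j]$ are called \emph{$j$-cells}.
A $j$-cell has weight at most $u_j$, and its set of neighbours is a nonempty subset of $S_j$.

\begin{lemma}
\label{lem:cores}
Let $j\leq2000$, and let $Z$ be a union of at most $\rho^j$ paths.
There is a family of disjoint connected subsets of $R$ that covers all but at most $u_j/4$ marks of $R$, and whose members $D$ satisfy
$$u_{16j}\leq w(D)\leq u_{4j},\qquad|N(D)|\leq\rho^{10j},\qquad D^{**}\cap Z=\emptyset\:.$$
\end{lemma}

\begin{proof}
Take the $4j$-cells, and discard those that meet $Z^{**}$ or have weight less than $u_{16j}$.
By (\ref{eq:Sj}) we have $|S_{4j}|\leq\rho^{10j}$, so the remaining cells have the three properties.
By Lemma~\ref{lem:sparse}, the cells that meet $Z^{**}$ have total weight at most $3\Sigma\rho^{-2j}$.
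Every cell meets $S_{4j}^*$, so by the same lemma the light cells have total weight at most $3\rho^{10j}\Sigma\rho^{-12j}$.
Finally, $w(S_{4j})\leq\rho^{10j}\leq\Sigma\rho^{-2j}$.
So we lose at most $7\Sigma\rho^{-2j}\leq u_j/4$ marks.
\end{proof}

Fix a family $\mathcal D$ given by Lemma~\ref{lem:cores} for $j=86$ and $Z=S_{42}$.
For $D\in\mathcal D$, the connected set $D^*$ avoids $S_{42}$, so it lies in a single 42-cell.
Call a set of marks \emph{scattered} if each of them lies in a member of $\mathcal D$ and no two lie in the same 42-cell.

\begin{lemma}
\label{lem:gain}
If a path $Q$ in $G[R]$ contains a scattered set of $k$ marks, where $k$ is ample, then $G[R]$ has a path of weight at least $W^\gamma$.
\end{lemma}

\begin{proof}
Let $D_1,\dots,D_k\in\mathcal D$ contain these marks.
The sets $D_i^*$ are disjoint subsets of $R$.
Also $w(D_i)\geq u_{1376}$ and $|N(D_i)|\leq\rho^{860}$.
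Since $k\leq\rho$, we may apply Lemma~\ref{lem:cores} with $j=1376$ and
$$Z=Q\cup N(D_1)\cup\dots\cup N(D_k)\:.$$
For each $i$, some member $E_i$ of the resulting family meets $D_i$.
The connected set $E_i^*$ avoids $Z$, so $E_i^*\subseteq D_i\setminus Q$.
Moreover, $u_{22016}\leq w(E_i)<W$ and $|N(E_i)|\leq\rho^{13760}$.
By the induction hypothesis, $G[E_i]$ has a path of weight at least
$$t=\left(W\rho^{-10^5\beta}\right)^\gamma=W^\gamma\rho^{-1/(6C)}\geq W^\gamma k^{-1/6}\:.$$
By Lemma~\ref{lem:close}, $G[E_i^*]$ has a cycle of weight at least $t/8$.

This cycle lies in $D_i$ and is disjoint from $Q$.
By Lemma~\ref{lem:detour}(b), no single vertex separates it from $Q$ in $G[D_i^*]$.
So there are two disjoint paths from the cycle to $Q$ in $G[D_i^*]$.
Together with the heavier arc of the cycle between them, they form an ear of $Q$ of weight at least $t/16$.
The $k$ ears are disjoint and lie in $R$.
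By Lemma~\ref{lem:zigzag}, $G[R]$ has a path of weight at least
$$k^{1/3}t/16\geq W^\gamma k^{1/6}/16\geq W^\gamma\:.\qedhere$$
\end{proof}

We can now complete the inductive step.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
\emph{Case I.}
Choose marks $x_i\in O_i$ one at a time, keeping the chosen set scattered.
At each step at most $mu_{42}+u_{86}/4<u_1\leq w(O_i)$ marks are excluded, so a choice is always possible.
Now (\ref{eq:caseI}) and Lemma~\ref{lem:gain} give the required path.

\emph{Case II.}
Lemma~\ref{lem:cores}, with $j=1$ and $Z=N(R)$, gives a connected set $D_0$ with
$$w(D_0)\geq u_{16},\qquad|N(D_0)|\leq\rho^{10},\qquad D_0^{**}\subseteq R\:.$$
Let $k_0=\lfloor s^{1/3}\rfloor$.

Suppose first that some connected set $A\subseteq D_0$ with $w(A)>u_{40}$ has no balanced separator of fewer than $k_0$ vertices.
Take the marks of $A$ that are covered by $\mathcal D$, and group them according to their 42-cells.
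Each group has weight at most $u_{42}\leq w(A)/(4k_0)$, and at most $u_{86}/4\leq w(A)/4$ marks are left out.
By Lemma~\ref{lem:linked}, $G[A]$ contains a comb with $k_0$ teeth whose tips form a scattered set.
Since $A^{**}\subseteq R$, Lemma~\ref{lem:comb} applies with $H=G[R]$.
It gives a path in $G[R]$ through $k$ tips, where $k_0^b\leq k\leq k_0$.
By (\ref{eq:s1}) we have $k\geq s^{1/B}\geq2^{24}$, and $\rho\leq s^{B^2}\leq k^C$.
So $k$ is ample, and Lemma~\ref{lem:gain} gives the required path.

Otherwise, we can split $D_0$ down to $u_{40}$ using separators of fewer than $k_0$ vertices.
Let $S$ consist of $N(D_0)$ and the removed vertices.
Then $|S|\leq\rho^{43}$, and every final component has a neighbour in $S$.
By Lemma~\ref{lem:sparse}, the components with a neighbour in $N(D_0)$ have total weight at most $3\rho^{10}\Sigma\rho^{-30}$.
Those of weight at most $u_{84}$ have total weight at most $3\rho^{43}\Sigma\rho^{-63}$.
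Since
$$6\Sigma\rho^{-20}+\rho^{43}<u_{16}\leq w(D_0)\:,$$
some component $R'$ is of neither kind.

Every neighbour of $R'$ belongs to the separator of a treated set that contains $R'$.
Hence, by (\ref{eq:s1}),
$$|N(R')|\leq k_0(1+41\log_2\rho)\leq\sqrt s\:.$$
Also $w(R')<W$, and
$$w(R')>u_{84}\geq W\rho^{-85}\geq Ws^{-\beta/2}\:.$$
The induction hypothesis, applied to $R'$ and $\sqrt s$, gives a path in $G[R']$ of weight at least $(W/s^\beta)^\gamma$.
\end{proof}

\section{Polytopes and manifolds}
\label{sec:polytopes}

In this section we deduce Theorems~\ref{thm:polytope} and~\ref{thm:manifold} by induction on the dimension.
The induction works because the conclusion of Theorem~\ref{thm:local} holds for every set $X$, and so implies that $G$ is $c$-traceable.

For a vertex $v$ of a polytope $P$, let $L(v)$ be the set of vertices other than $v$ that lie in a common facet with $v$.
The following fact is standard (see Ziegler~\cite[Chapter~8]{Z}), and we recall its proof.

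\begin{lemma}
\label{lem:link}
If $P$ has dimension $d\geq3$ and graph $G$, then $G[L(v)]$ has a spanning subgraph isomorphic to the graph of a $(d-1)$-dimensional polytope.
\end{lemma}

\begin{proof}
Let $o$ be an interior point of $P$, and let $q=v+\varepsilon(v-o)$ for a small $\varepsilon>0$.
Then $q$ is beyond the facets that contain $v$ and beneath all the others.
Let $P'=\conv(P\cup\{q\})$.
By the beneath--beyond theorem~\cite[Theorem~5.2.1]{G}, the proper faces of $P'$ that strictly contain $q$ are exactly the pyramids $\conv(F\cup\{q\})$, where $F$ is a nonempty face of $P$ lying both in a facet that contains $v$ and in a facet that does not.
The vertices of $P$ with this property are exactly those of $L(v)$.
So the vertex figure of $P'$ at $q$ is a $(d-1)$-dimensional polytope whose vertices correspond to $L(v)$, and whose edges correspond to some of the edges of $G[L(v)]$.
\end{proof}

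\begin{proof}[Proof of Theorem~\ref{thm:polytope}]
The graph of a polygon is 1-traceable, so put $c_2=1$.
Let $d\geq3$.
The sets $L(v)$ satisfy (L1) and (L3), because every edge lies in a facet and every facet has at least three vertices.
They satisfy (L2) by Lemma~\ref{lem:link} and Balinski's theorem~\cite{B} that the graph of a $k$-dimensional polytope is $k$-connected.
By Lemma~\ref{lem:link} and induction, each $G[L(v)]$ is $c_{d-1}$-traceable.
Theorem~\ref{thm:local} now gives $c_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifold}]
For (a), take $L(v)=N(v)$ in a locally Hamiltonian graph.
In a polyhedral map, the faces at $v$ form a wheel whose rim may be subdivided, and we let $L(v)$ be the vertex set of the rim.
In both cases we obtain a link system in which every link has a spanning cycle.
So Theorem~\ref{thm:local} applies with $a=1$.

We prove (b) for every \emph{normal pseudomanifold} of dimension $k$.
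This is a pure $k$-dimensional simplicial complex in which every face of dimension $k-1$ lies in exactly two facets, and every face of smaller dimension, including the empty face, has a connected link.
Triangulations of closed connected manifolds have these properties, and the link of a vertex is a normal pseudomanifold of dimension $k-1$.
For $k=1$ the complex is a cycle.
For $k\geq2$, take $L(v)=N(v)$, which is the vertex set of the link of $v$.
Conditions (L1) and (L3) are immediate.
By induction and Lemma~\ref{lem:detour}(a), each $G[L(v)]$ is 2-connected, and it is $a$-traceable for some $a$ depending only on $k$.
Theorem~\ref{thm:local} completes the induction.
\end{proof}

\begin{remark}
The exponents must depend on the dimension, as the following well-known example shows.
A cyclic $d$-dimensional polytope with $k$ vertices has $\Theta(k^{\lfloor d/2\rfloor})$ facets.
After a pyramid is glued onto each facet, every path has at most $2k+1$ vertices.
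Hence $c_d\leq1/\lfloor d/2\rfloor$.
\end{remark}

\end{document}
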